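\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}
\usepackage{hyperref}
\usepackage[margin=2.47cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{ass}{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\title[Vlasov--Stokes limit for particles of arbitrary shapes]{On the Vlasov--Stokes limit of a cloud of inertial, spinning particles of arbitrary shapes}
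\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ rigid particles of arbitrary shapes, with size and mass of order $1/N$, which translate and rotate by Newton's laws in a steady Stokes flow. Two particles stick together when their gap reaches an arbitrarily small fixed fraction of their size. There is no other regularization and no noise. For independent initial data and on any bounded time interval, we prove that with high probability only $O(N/\log N)$ particles stick, and that all limit points as $N\to\infty$ are weak solutions of a Vlasov--Stokes system. The particles spin at a rate of order $N$, and the Brinkman force in this system is averaged over the motion of a free top. For spheroids, rods, disks and other uniaxial bodies the averaged system is explicit and, for regular data, the whole sequence converges to its global classical solution.
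\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the coupled motion of a viscous incompressible fluid and of many small, heavy, rigid particles. When $N$ particles have diameters of order $1/N$, their total drag is of order one and enters the fluid equation as the force introduced by {\sc H.C. Brinkman} \cite{Brinkman}. For prescribed positions and velocities this limit is well understood \cite{Allaire,DGR,Hillairet,CH,HJ}. Hillairet, Moussa and Sueur \cite{HMS} computed the force for particles of arbitrary shapes in prescribed translation and rotation.

These static results are a step towards the kinetic equations of sprays, in which the particles obey Newton's laws. The derivation of such equations is described as wide open in \cite{HJ}. Dynamical limits are known for inertialess particles \cite{Hofer,Mecherbet,Duerinckx}. With inertia, the closest results are those of H\"ofer and Schubert \cite{HS}, who obtain the Vlasov--Stokes system perturbatively for very small inertia, and of H\"ofer, Mecherbet and Schubert \cite{HoMS}, who obtain its monokinetic form. Both concern spheres. Kinetic equations have also been derived from stochastic particle systems in which the drag law is postulated and smoothed \cite{FLR,GOPR}.

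Here we derive a kinetic equation for arbitrary shapes, inertia of order one, velocity distributions that are not monokinetic, and arbitrarily long times. With such data nothing keeps the particles apart, so the model needs a contact law. We use adhesion, and we prove that it leaves no trace in the limit.

\subsection{Notations}
Throughout, $\eps=1/N$. We denote by $V$ the space of divergence-free fields $u\in L^6(\R^3)$ with $\nabla u\in L^2(\R^3)$, by $D(u)$ the symmetric gradient, and by $\Phi$ the Oseen tensor. On $V$ we have $2\int D(u):D(w)=\int\nabla u:\nabla w$. A vector $\zeta=(a,b)\in\R^6$ is identified with the rigid field $\zeta(y)=a+b\times y$.

We fix a finite set $\mathcal S$ of species. Species $s$ has a shape $\mathcal B_s\subset B(0,R_0)$, which is the closure of a bounded Lipschitz domain, a mass $m_s>0$ with center at the origin, and a positive definite inertia matrix $J_s$. The state of a particle is
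\[
z=(x,v,Q,L,s)\in\cZ:=\R^3\times\R^3\times \mathrm{SO}_3(\R)\times\R^3\times\mathcal S ,
\]
that is its position, velocity, orientation, rescaled angular momentum and species. The measure $\dd z$ is the product of the Lebesgue measures, the normalized Haar measure and the counting measure. We set $m=m_s$ and
\[
\omega=QJ_s^{-1}Q^\top L,\qquad \xi=(v,\omega),\qquad \bI(z)=\operatorname{diag}(m\,\mathrm{Id},\,QJ_sQ^\top),\qquad E(z)=\tfrac12\,\xi\cdot\bI(z)\xi ,
\]
as well as $|z|^2=|x|^2+|v|^2+|L|^2$ and $\langle z\rangle^2=1+|z|^2$. Constants $C$ may depend on all the data and on the final time $T$, but never on $N$.

\subsection{The system}
Particle $i$, in state $z_i$, occupies $B_i=x_i+\eps Q_i\mathcal B_{s_i}$. Its physical mass is $\eps m_i$, with $m_i=m_{s_i}$, and its physical angular velocity is $\omega_i/\eps$. The fluid velocity solves the Stokes equations outside the particles with no-slip conditions. In other words, $u^N$ minimizes $\int|\nabla u|^2$ among the fields $u\in V$ such that
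\[
u(x)=\xi_i\big((x-x_i)/\eps\big)\quad\text{on } B_i,\qquad i=1,\dots,N .
\]
The force $\eps F_i$ and the torque $\eps^2K_i$ exerted by particle $i$ on the fluid are characterized, with $\cF_i=(F_i,K_i)$, by
\begin{equation}\label{eq:force}
2\int_{\R^3} D(u^N):D(\phi)=\eps\sum_i\cF_i\cdot\zeta_i
\quad\text{if $\phi\in V$ and $\phi(x)=\zeta_i\big((x-x_i)/\eps\big)$ on each $B_i$.}
\end{equation}
Thus $(\cF_i)_i=\cR\bxi$, where $\bxi=(\xi_i)_i$ and $\cR$ is a symmetric nonnegative matrix depending on all positions and orientations. With a constant gravity $g\in\R^3$, a particle that is not attached to another one obeys
\begin{equation}\label{eq:newton}
\dot x_i=v_i,\qquad m_i\dot v_i=m_ig-F_i,\qquad \dot Q_i=\eps^{-1}\omega_i\times Q_i,\qquad \dot L_i=-K_i .
\end{equation}

To describe contacts, let $q_i\in \mathrm{SE}(3)$ be the displacement $y\mapsto x_i/\eps+Q_iy$. For each pair of species we are given a smooth function $\beta_{ss'}$ on $\mathrm{SE}(3)$, which measures the gap. For $i<j$ we put $\beta_{ij}=\beta_{s_is_j}(q_i^{-1}q_j)$. The particles are grouped into rigid \emph{aggregates}, which initially are singletons.
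\begin{itemize}
\item Each aggregate moves as one rigid body, under its weight and the hydrodynamic forces and torques on its members.
\item When $\beta_{ij}$ vanishes for two particles of different aggregates, these aggregates merge and keep their total linear and angular momenta. Simultaneous contacts are treated one after the other in lexicographic order.
\end{itemize}
Aggregates stay in the fluid, and each of their members keeps a state $z_i(t)\in\cZ$. We denote by $k(t)$ the number of mergers up to time $t$ and by $I(t)$ the set of particles that are still \emph{free}, so that $N-\#I(t)\leq 2k(t)$. The cloud is described by
\[
S^N(t)=\frac1N\sum_{i=1}^N\delta_{z_i(t)} .
\]

\subsection{Stokes' resistance matrix and the limit system}
For $\zeta\in\R^6$, let $W_\zeta$ minimize the Dirichlet integral among the fields of $V$ equal to $\zeta$ on $Q\mathcal B_s$. The resistance matrix is the positive definite matrix given by $\zeta\cdot\bM(z)\zeta=\int|\nabla W_\zeta|^2$. It depends only on $(Q,s)$, and we split it into $3\times3$ blocks as in \cite{HMS}:
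\[
\bM=\begin{pmatrix}\bM_I&\bM_{II}^\top\\ \bM_{II}&\bM_{III}\end{pmatrix}.
\]
The trace $\tau(z)=\tr(\bI(z)^{-1}\bM(z))$ depends only on $s$. Given a velocity field $u$, we define
\[
\cF[u]=(F[u],K[u])=\bM(z)\big(v-u(x),\omega\big),\qquad
Y_u\cdot\nabla=v\cdot\nabla_x+\Big(g-\frac{F[u]}m\Big)\cdot\nabla_v-K[u]\cdot\nabla_L .
\]

Angular velocities of order $N$ are those allowed in \cite{HMS}. By \eqref{eq:newton}, they are also those that the torque produces when $\bM_{II}\neq0$. The orientation is then a fast variable. Let $\cX$ be the vector field of the free top on $\cZ$: $\dot Q=\omega\times Q$, with $x,v,L,s$ constant. Its flow preserves $\dd z$. A function $\psi$ with $\cX\psi=0$ is called a \emph{first integral}.

A \emph{weak solution of the averaged Vlasov--Stokes system} on $(0,T)$ with datum $f_0$ is a family of probability densities $f(t)$ on $\cZ$ and a field $u\in L^\infty(0,T;V)$ such that $\int|z|^2f(t)$ is bounded, $\int_0^T\!\int|u|^2f<\infty$, and the following conditions hold. In the sense of distributions,
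\begin{equation}\label{eq:W1}
\cX f=0,\qquad -\Delta u+\nabla p=\sum_s\int F[u]\,f\dd v\dd Q\dd L .
\end{equation}
For every $\psi\in C^1_c([0,T)\times\cZ)$ with $\cX\psi=0$,
\begin{equation}\label{eq:W2}
\int_0^T\!\!\int_\cZ(\partial_t\psi+Y_u\cdot\nabla\psi)f+\int_\cZ\psi(0)f_0=0 .
\end{equation}
For almost every $t$, with $\bar\tau=\int\tau f_0$,
\begin{align}
\int Ef(t)+\int_0^t\Big(\|\nabla u\|_{L^2}^2+\int\cF[u]\cdot\bM^{-1}\cF[u]\,f\Big)&\leq\int Ef_0+\int_0^t\!\!\int m\,g\cdot v\,f,\label{eq:W3}\\
\int f(t)\log f(t)&\leq\int f_0\log f_0+\bar\tau t .\label{eq:W4}
\end{align}
The force in \eqref{eq:W1} is that of \cite{HMS}, including the term $\bM_{II}^\top\omega$ due to rotation. In the action--angle charts of Lemma \ref{lem:charts}, \eqref{eq:W2} is the Vlasov equation with coefficients averaged along the flow of $\cX$.

\subsection{Assumptions}
\begin{ass}\label{ass:1}
Contact: each set $\{\beta_{ss'}\leq0\}$ is compact, $0$ is a regular value of $\beta_{ss'}$, and $\beta_{ss'}(q)<0$ whenever $\mathcal B_s$ and $q\mathcal B_{s'}$ intersect.
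\end{ass}
By compactness there is $\kappa>0$ such that the particles always stay at distance at least $\kappa\eps$ from each other. The adhesive layer may be as thin as we wish: it suffices to smooth the distance between the two bodies and to subtract a small regular value. There are at most $N-1$ mergers, and $\cR$ is smooth (Lemma \ref{lem:smooth}). With the energy balance \eqref{eq:energy} below, this shows that the dynamics is defined for all times.

\begin{ass}\label{ass:2}
Initial data: $f_0$ is a probability density on $\cZ$ with $f_0\leq Ce^{-|z|^2/C}$. The law $\mathbb P$ of the initial states $(z_i^0)_{i=1}^N$ is $f_0^{\otimes N}$ conditioned on $\beta_{ij}>0$ for all $i<j$.
\end{ass}
The conditioning event has probability $1-O(N^2\eps^3)=1-O(1/N)$.

\subsection{Statement}
\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:1} and \ref{ass:2} hold and let $T>0$. There are sets $\mathcal G_N$ of initial data, with $\mathbb P(\mathcal G_N)\to1$, having the following properties.
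\begin{enumerate}
\item On $\mathcal G_N$, the number of mergers satisfies $k(T)\leq CN/\log N$.
\item Every sequence of solutions with $N\to\infty$ and data in $\mathcal G_N$ has a subsequence along which
\[
S^N(t)\to f(t)\ \text{ narrowly for a.e. } t,\qquad u^N\overset{*}{\rightharpoonup} u\ \text{ in } L^\infty(0,T;V),
\]
where $(f,u)$ is a weak solution of the averaged Vlasov--Stokes system with datum $f_0$.
\end{enumerate}
\end{theorem}

For a large class of shapes we can also prove that the limit is unique. We call a species \emph{uniaxial} if $\bM_{II}=0$ and if, at $Q=\mathrm{Id}$, each of $J_s$, $\bM_I$, $\bM_{III}$ is of the form $\alpha_\perp\mathrm{Id}+(\alpha_\parallel-\alpha_\perp)e_3\otimes e_3$. This holds for homogeneous, centrally symmetric bodies that are invariant under a rotation of order at least three about $e_3$. Examples are balls, spheroids, circular rods and disks, and hexagonal prisms.

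Let $\mu_\parallel,\mu_\perp$ be the eigenvalues of $\bM_I$, and $\lambda_\parallel,\lambda_\perp$ those of $\bM_{III}J_s^{-1}$, at $Q=\mathrm{Id}$. We put $e=Qe_3$, $\hat L=L/|L|$, $c=\hat L\cdot e$, and
\[
A=\mu_\perp\mathrm{Id}+(\mu_\parallel-\mu_\perp)\Big(c^2\,\hat L\otimes\hat L+\frac{1-c^2}2(\mathrm{Id}-\hat L\otimes\hat L)\Big),\qquad
\Lambda=\lambda_\perp+(\lambda_\parallel-\lambda_\perp)c^2 .
\]
For densities depending only on $(x,v,L,c,s)$, the limit system reads
\begin{equation}\label{eq:uni}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\div_v\big((g+\tfrac1mA(u-v))f\big)-\div_L(\Lambda Lf)+(\lambda_\perp-\lambda_\parallel)\,\partial_c\big(c(1-c^2)f\big)=0,\\
&-\Delta u+\nabla p=\sum_s\int A(v-u)f\dd v\dd L\,\frac{\mathrm dc}2,\qquad \div u=0 .
\end{aligned}
\right.
\end{equation}

\begin{theorem}\label{thm:uni}
Let Assumptions \ref{ass:1} and \ref{ass:2} hold. Assume that all species are uniaxial, and that $f_0$ is positive, $C^1$, independent of $Q$, with $|\nabla\log f_0|\leq C\langle z\rangle$. Then \eqref{eq:uni} has a global solution $(\bar f,\bar u)$ with datum $f_0$, where $\bar f$ is $C^1$ on $\{L\neq0\}$ and $\bar u\in C([0,\infty);C^1_b\cap V)$. It is the only weak solution of the averaged Vlasov--Stokes system. For every $T>0$ and $\phi\in L^1(0,T;V)$,
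\[
\int_0^Td_{\rm BL}\big(S^N(t),\bar f(t)\big)\dd t\to0
\quad\text{and}\quad
\int_0^T\!\!\int\nabla(u^N-\bar u):\nabla\phi\to0\qquad\text{in probability,}
\]
where $d_{\rm BL}$ is the bounded Lipschitz distance.
\end{theorem}

\begin{remark}
For balls, $A$ is scalar, and integrating in $(L,c)$ gives the usual polydisperse Vlasov--Stokes system. For other uniaxial bodies the direction $\hat L$ is conserved, and each particle feels an anisotropic drag aligned with it.
\end{remark}

\subsection{Comments and organization of the paper}
We never compare the particles with mean-field trajectories. Such a comparison would be unstable, since an error of order $1/N$ on $L$ changes the orientation at order one. We control phase-space volume instead. Friction contracts it by a factor at most $e^{CN}$. A merger confines a relative position to a set of cross-section $\eps^2$, and adhesion freezes this small factor for all later times. The resulting inequality, Proposition \ref{prop:liouville}, is the core of the paper. It bounds at once the number of mergers, the number of close neighbours and the entropy of the limit.

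Several ideas come from earlier work. The count of contact sequences is in the spirit of Lanford \cite{Lanford}. The use of entropy bounds for the $N$-particle law goes back to Yau \cite{Yau}, and to Jabin and Wang \cite{JW} for Vlasov equations. The local computation of the drag follows \cite{Hillairet,HMS}. The formulation \eqref{eq:W1}--\eqref{eq:W2} is the one used for gyrokinetic limits \cite{Bostan}.

The results have limits. Adhesion is used in an essential way: we do not treat the model without a contact law, nor a fluid with inertia. We obtain no rate of convergence. For general shapes we do not prove uniqueness of the limit.

Section \ref{sec:stokes} collects estimates on the Stokes problem. Sections \ref{sec:main} and \ref{sec:uni} contain the proofs of Theorems \ref{thm:main} and \ref{thm:uni}. Three classical facts are recalled in the appendix.

\section{Reminders on the Stokes problem}\label{sec:stokes}

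In this section the configuration is fixed, with gaps at least $\kappa\eps$, and we write $u=u^N$.

\subsection{General configurations}
A smooth divergence-free field $\psi$ is the curl of $P\psi(y)=\int_0^1t\,\psi(ty)\times y\dd t$. Let $\chi_i$ be a smooth cut-off, equal to $1$ near $Q_i\mathcal B_{s_i}$ and supported within distance $\kappa/3$ of this set. We define
\[
\mathcal L_i\psi(x)=\big[\curl(\chi_iP\psi)\big]\big((x-x_i)/\eps\big).
\]
These fields are divergence-free and have disjoint supports. Moreover $\mathcal L_i\psi=\psi((\cdot-x_i)/\eps)$ near $B_i$, and
\begin{equation}\label{eq:lift}
\|\nabla\mathcal L_i\psi\|_{L^2}^2\leq C\eps\|\psi\|^2_{C^2(B(0,R_0+\kappa))}.
\end{equation}

\begin{lemma}\label{lem:general}
We have $\|\nabla u\|_{L^2}^2=\eps\,\bxi\cdot\cR\bxi$ and $0\leq\cR\leq C$. For every divergence-free $\phi\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:monopole}
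\Big|\int\nabla u:\nabla\phi-\eps\sum_iF_i\cdot\phi(x_i)\Big|\leq C_\phi\,\eps\|\nabla u\|_{L^2}.
\end{equation}
\end{lemma}
\begin{proof}
The identity is \eqref{eq:force} with $\phi=u$. The bound on $\cR$ follows by comparing $u$ with $\sum_i\mathcal L_i\xi_i$. For \eqref{eq:monopole}, let $\psi_i(y)=\phi(x_i+\eps y)-\phi(x_i)$. The field $\phi-\sum_i\mathcal L_i\psi_i$ equals $\phi(x_i)$ on $B_i$, so it can be used in \eqref{eq:force}. By \eqref{eq:lift}, $\|\nabla\sum_i\mathcal L_i\psi_i\|_{L^2}^2\leq C_\phi N\eps^3$.
\end{proof}

\subsection{Isolated particles}
Let $d_i=\min_{j\neq i}|x_i-x_j|$, and let $\cR_{ii}$ be the $i$th diagonal $6\times6$ block of $\cR$.

\begin{lemma}\label{lem:isolated}
Let $\rho\geq4R_0$, $d_i\geq2\eps\rho$, $O_i=B(x_i,\eps\rho)$ and $\bM_i=\bM(z_i)$. Then
\begin{align}
\cR_{ii}&\leq\bM_i+C/\rho,\label{eq:iso1}\\
\eps\,\cF_i\cdot\bM_i^{-1}\cF_i&\leq(1+C/\rho)\;2\int_{O_i}|D(u)|^2,\label{eq:iso2}\\
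\eps\Big|\cF_i-\bM_i\Big(v_i-\fint_{O_i}u,\ \omega_i\Big)\Big|^2&\leq\frac C\rho\int_{O_i}|\nabla u|^2 .\label{eq:iso3}
\end{align}
\end{lemma}
\begin{proof}
We use the variable $y=(x-x_i)/\eps$ and set $U(y)=u(x)$. For $|y|\geq2R_0$, the exterior solution satisfies $|W_\zeta|+|y||\nabla W_\zeta|\leq C|\zeta|/|y|$, see \cite{Galdi,HMS}. Let $\widetilde W$ be its truncation to $B(0,\rho)$ given by Lemma \ref{lem:cut}. Then
\begin{equation}\label{eq:tail}
\int_{|y|>\rho/2}|\nabla W_\zeta|^2+|\nabla\widetilde W|^2\leq C|\zeta|^2/\rho,
\qquad\text{hence}\qquad 2\int|D(\widetilde W)|^2\leq\zeta\cdot\bM_i\zeta+C|\zeta|^2/\rho .
\end{equation}
Since $\widetilde W$ vanishes on the other particles, this proves \eqref{eq:iso1}. By \eqref{eq:force},
\begin{equation}\label{eq:test}
\cF_i\cdot\zeta=2\int_{B(0,\rho)}D(U):D(\widetilde W).
\end{equation}
Taking $\zeta=\bM_i^{-1}\cF_i$ and using the Cauchy--Schwarz inequality gives \eqref{eq:iso2}.

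Let $\widetilde U$ be the truncation of $U-\fint_{O_i}u$. By the Poincar\'e inequality, $\|\nabla\widetilde U\|_{L^2}\leq C\|\nabla U\|_{L^2(B(0,\rho))}$. Since $\widetilde U$ is rigid on the body, the weak formulation for $W_\zeta$ gives
\[
2\int D(\widetilde U):D(W_\zeta)=\bM_i\Big(v_i-\fint_{O_i}u,\ \omega_i\Big)\cdot\zeta .
\]
The integrand here and the one in \eqref{eq:test} agree on $B(0,\rho/2)$. By \eqref{eq:tail}, the two integrals differ by at most $C\rho^{-1/2}|\zeta|\,\|\nabla U\|_{L^2(B(0,\rho))}$. This is \eqref{eq:iso3}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Uniform bounds}
We equip $\R^{6N}$ with the kinetic norm $\|\bxi\|^2=\sum_i\xi_i\cdot\bI(z_i)\xi_i$. At a merger, conservation of momenta means that $\bxi$ is projected orthogonally onto the velocities compatible with the new aggregates. Let $\eta_l$ be the component lost at the $l$th merger. The energy balance is
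\begin{equation}\label{eq:energy}
\langle S^N(t),E\rangle+\int_0^t\|\nabla u^N\|_{L^2}^2+\frac\eps2\sum_{l\leq k(t)}\|\eta_l\|^2=\langle S^N(0),E\rangle+\int_0^t\langle S^N,m\,g\cdot v\rangle .
\end{equation}
Let $\mathcal A_N$ be the set of initial data with all $\beta_{ij}>0$ and $\langle S^N(0),|z|^2\rangle\leq1+\int|z|^2f_0$. Then $\mathbb P(\mathcal A_N)\to1$. We also introduce
\[
\Theta(t)=\int_0^t\sum_i\tr\big(\bI(z_i)^{-1}\cR_{ii}\big).
\]
Gr\"onwall's lemma and Lemma \ref{lem:general} show that, on $\mathcal A_N$ and for $t\leq T$,
\begin{equation}\label{eq:bounds}
\eps\sum_i\big(|z_i|^2+|\cF_i|^2\big)+\|\nabla u^N\|^2_{L^2}+\eps\sum_{l\leq k(t)}\|\eta_l\|^2+\eps\,\Theta(t)\leq C .
\end{equation}

\subsection{Road map of the rest of the proof}
We first prove a volume inequality for the sticky dynamics (Section \ref{sec:liouville}) and use it to select the sets $\mathcal G_N$ (Section \ref{sec:good}). The remaining steps are deterministic. The entropy bound makes the limit absolutely continuous, and this prevents the fast rotations from synchronizing (Section \ref{sec:mixing}). Hence $S^N$ does not oscillate in time, and we can pass to the limit in the product of $S^N$ with the fluid velocity (Section \ref{sec:brinkman}).

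\subsection{A Liouville inequality for sticky bodies}\label{sec:liouville}

\begin{proposition}\label{prop:liouville}
For each $I\subset\{1,\dots,N\}$, let $\Psi_I\geq0$ be a measurable function on $\cZ^I$ with integral at most $1$. Then, for every $t\leq T$,
\[
\int_{\mathcal A_N}N^{k(t)/10}\,e^{-\Theta(t)}\,\Psi_{I(t)}\big((z_i(t))_{i\in I(t)}\big)\dd z_1^0\cdots\dd z_N^0\leq\exp\big(CN^{9/10}\big),
\]
where $C$ does not depend on the functions $\Psi_I$.
\end{proposition}

\begin{proof}
We fix the species until the last step.

\smallskip
\emph{Step 1: phase spaces.} We record each merger by the pair $ij$ that triggered it. These pairs form a forest $\Gamma$ on $\{1,\dots,N\}$, whose trees are the aggregates. For a configuration $q=(q_i)_i$, let $\mathcal V_\Gamma(q)\subset\R^{6N}$ be the space of velocities that are rigid on each tree. Let $\dd_\Gamma\bxi$ be the Lebesgue measure on it induced by the kinetic norm. With $\dd q=\prod_i\mathrm dx_i\dd Q_i$, we set
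\[
\sigma_\Gamma=\prod_{ij\in\Gamma}\delta(\beta_{ij})\dd q\dd_\Gamma\bxi .
\]
Since $\Gamma$ has no cycle, we may take as coordinates the position and orientation of one particle in each tree, together with the relative displacements $q_i^{-1}q_j$ along the edges. The Haar measure of $\mathrm{SE}(3)$ is invariant on both sides. So in these coordinates $\dd q$ is a product of Haar measures, with a factor $\eps^3$ for each edge. By Assumption \ref{ass:1}, the Dirac masses are therefore well defined, and each edge has total mass at most $C\eps^3$.

Between mergers the relative displacements along the edges are constant. The vector field of the dynamics is the sum of three parts:
\begin{itemize}
\item the free rigid motion of the aggregates, which preserves $\sigma_\Gamma$ by Liouville's theorem;
\item gravity, which is a translation in $\mathcal V_\Gamma(q)$;
\item friction, which is the linear field $-\Pi_\Gamma\bI^{-1}\cR\bxi$ on $\mathcal V_\Gamma(q)$, where $\Pi_\Gamma$ is the orthogonal projection and $\bI=\operatorname{diag}(\bI(z_i))_i$.
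\end{itemize}
The operator $\bI^{-1}\cR$ is symmetric and nonnegative for the kinetic scalar product. Its compression to $\mathcal V_\Gamma(q)$ thus has trace at most $\tr(\bI^{-1}\cR)=\dot\Theta$. Hence the divergence of the dynamics with respect to $\sigma_\Gamma$ is at least $-\dot\Theta$.

Write $\Delta\Theta$ for the increment of $\Theta$ along a piece of trajectory. We obtain two facts.
\begin{enumerate}
\item[(a)] Over a time interval without merger, the flow sends $e^{-\Delta\Theta}\sigma_\Gamma$ to a measure bounded by $\sigma_\Gamma$.
\item[(b)] Consider the states whose next merger is triggered by $ij$. The map giving the time of this merger and the state just before it sends $e^{-\Delta\Theta}\sigma_\Gamma$ to a measure bounded by $\mathrm dt\otimes|\dot\beta_{ij}|\,\delta(\beta_{ij})\,\sigma_\Gamma$.
\end{enumerate}
Fact (b) is the area formula applied to the inverse map, which is the backward flow issued from the hypersurface $\{\beta_{ij}=0\}$. It shows in particular that grazing contacts have measure zero.

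\smallskip
\emph{Step 2: one merger.} Let $\Gamma'=\Gamma\cup\{ij\}$. On the hypersurface we write $\bxi=\bxi'+\eta$, with $\bxi'\in\mathcal V_{\Gamma'}(q)$ and $\eta$ in the orthogonal complement of $\mathcal V_{\Gamma'}(q)$ in $\mathcal V_\Gamma(q)$. This complement has dimension $6$. The velocity after the merger is $\bxi'$, and
\[
\delta(\beta_{ij})\,\sigma_\Gamma=\sigma_{\Gamma'}\otimes\mathrm d\eta .
\]
The derivative $\dot\beta_{ij}$ is a linear form in $(\xi_i,\xi_j)$ with coefficients $O(1/\eps)$. It vanishes when $i$ and $j$ move as one rigid body, so $|\dot\beta_{ij}|\leq C\|\eta\|/\eps$.

Let $\alpha\in(0,1]$. We have $\int_{\R^6}|\eta|e^{-\alpha|\eta|^2}\dd\eta=C\alpha^{-7/2}$. Therefore the map giving the time of the merger and the state just after it sends $e^{-\Delta\Theta-\alpha\|\eta\|^2}\sigma_\Gamma$ to a measure bounded by
\begin{equation}\label{eq:onemerger}
C\eps^{-1}\alpha^{-7/2}\dd t\otimes\sigma_{\Gamma'} .
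\end{equation}
A contact between two different trees of $\Gamma'$ is a $\sigma_{\Gamma'}$-null event. So, outside a null set, only one merger occurs at a time.

\smallskip
\emph{Step 3: summation.} Fix an ordered list of $k$ pairs forming a forest $\Gamma$, and let $I$ be its set of isolated vertices. Consider the initial data whose mergers up to time $t$ are given by this list. We apply \eqref{eq:onemerger} $k$ times, then (a), and integrate over the times $0<t_1<\dots<t_k<t$. The map giving the state at time $t$ sends $\exp(-\Theta(t)-\alpha\sum_l\|\eta_l\|^2)\,\sigma_\emptyset$, restricted to these data, to a measure bounded by
\[
\frac1{k!}\big(C\eps^{-1}\alpha^{-7/2}\big)^k\sigma_\Gamma .
\]
On $\mathcal A_N$, the bound \eqref{eq:bounds} gives
\[
1\leq e^{C\alpha N}\exp\Big(-\alpha\sum_l\|\eta_l\|^2-\alpha\sum_{i\notin I}\big(|x_i(t)|^2+2E(z_i(t))\big)\Big).
\]
We insert this factor in the integral to be estimated. The measure $\sigma_\Gamma$ is a product over the trees. Each edge contributes at most $C\eps^3$. Each of the at most $k$ nontrivial trees contributes at most $C\alpha^{-3/2}$ for its position and $C\alpha^{-3}$ for its velocity.

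For a single particle, the kinetic measure and $\mathrm dv\dd L$ differ by a constant depending only on the species. For $i\in I$ these constants cancel between times $0$ and $t$. After summing over species, the free particles contribute $\int\Psi_I\leq1$. The constants and the species of the at most $2k$ other particles cost a factor $C^k$.

Each list thus contributes at most $N^{k/10}e^{C\alpha N}(C\eps^2\alpha^{-8})^k/k!$. There are at most $N^{2k}=\eps^{-2k}$ lists. With $\alpha=N^{-1/10}$, the total is at most
\[
e^{CN^{9/10}}\sum_{k\geq0}\frac{(CN^{9/10})^k}{k!}. \qedhere
\]
\end{proof}

\subsection{The good initial data}\label{sec:good}
Let $\gamma$ be the probability density on $\cZ$ proportional to $e^{-|z|}$. Let $\mathcal D$ be the set of densities $e^\psi\gamma/\int e^\psi\gamma$, where $\psi$ runs over a countable dense subset of $C_c(\cZ)$. For $r\in\{2^{-j}:j\geq1\}$ we set
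\[
n_r(t)=\eps\,\#\{i:\ d_i(t)<rN^{-1/3}\}.
\]

\begin{proposition}\label{prop:good}
There are sets $\mathcal G_N\subset\mathcal A_N$ with $\mathbb P(\mathcal G_N)\to1$, on which $k(T)\leq CN/\log N$, such that along every sequence of data in $\mathcal G_N$:
\begin{enumerate}
\item[(G1)] $S^N(0)\to f_0$ narrowly and $\langle S^N(0),E\rangle\to\int Ef_0$;
\item[(G2)] $\limsup_N\int_0^Tn_r(t)\dd t\leq C/|\log r|$ for every $r$, with $C$ independent of $r$;
\item[(G3)] $\int_0^T\big(\langle S^N(t),\log\varphi\rangle-\int f_0\log f_0-\bar\tau t\big)_+\dd t\to0$ for every $\varphi\in\mathcal D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Conditions (G1)--(G3) state that countably many nonnegative random variables tend to $0$. By a diagonal argument, it suffices to prove that each of them does so in probability. The law of large numbers gives (G1), and also $\langle S^N(0),\log f_0\rangle\to\int f_0\log f_0$.

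For large $N$, the density of $\mathbb P$ is at most $2\prod_if_0(z_i^0)$. Proposition \ref{prop:liouville} therefore gives
\begin{equation}\label{eq:expmoment}
\mathbb E\Big[\mathbf 1_{\mathcal A_N}N^{k(t)/10}\,\frac{e^{-\Theta(t)}\Psi_{I(t)}}{\prod_if_0(z_i^0)}\Big]\leq2\exp\big(CN^{9/10}\big).
\end{equation}
By \eqref{eq:bounds} and the boundedness of $f_0$, we have on $\mathcal A_N$
\begin{equation}\label{eq:crude}
e^{-\Theta(t)}\prod_{i\in I(t)}\gamma(z_i(t))\geq e^{-CN}\prod_if_0(z_i^0).
\end{equation}

\emph{Mergers.} With $\Psi_I=\prod_{i\in I}\gamma(z_i)$ we get $\mathbb E[\mathbf 1_{\mathcal A_N}N^{k(T)/10}]\leq e^{CN}$. By Markov's inequality, $k(T)\leq CN/\log N$ on $\mathcal A_N$, outside an event of probability $e^{-N}$.

\emph{Distances.} Let $\ell=rN^{-1/3}$. Call $i\in I$ \emph{late} if $|x_i-x_j|<2\ell$ for some $j\in I$ with $j<i$. Let $\nu$ be the number of late particles. Integrating the variables in decreasing order of their labels gives
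\[
\int r^{-3\nu}\prod_{i\in I}\gamma(z_i)\dd z_i\leq(1+Cr^{-3}N\ell^3)^N\leq C^N .
\]
We apply \eqref{eq:expmoment} with $\Psi_I=C^{-N}r^{-3\nu}\prod_{i\in I}\gamma(z_i)$ and use \eqref{eq:crude}. For each $t$, it follows that $\nu(t)\leq CN/|\log r|$ on $\mathcal A_N$, outside an event of probability $e^{-N}$. By Fubini's theorem, the set of times at which this bound fails has a measure tending to $0$ in probability.

Free particles that are not late are at mutual distances at least $2\ell$. So any particle lies at distance less than $\ell$ from at most one of them. Hence $n_r(t)\leq2\eps(\nu(t)+2k(t))$, and (G2) follows.

\emph{Entropy.} Take $\Psi_I=\prod_{i\in I}\varphi(z_i)$ in \eqref{eq:expmoment}. By Markov's inequality and Fubini's theorem,
\[
\eps\sum_{i\in I(t)}\log\varphi(z_i(t))\leq\eps\,\Theta(t)+\langle S^N(0),\log f_0\rangle+N^{-1/20}
\]
outside a set of times whose measure tends to $0$ in probability. On $\mathcal A_N$ the left-hand side is bounded, and it differs from $\langle S^N(t),\log\varphi\rangle$ by at most $C_\varphi(k(T)/N)^{1/2}$. Next we use \eqref{eq:iso1} with $2\eps\rho=\ell$ for the particles with $d_i\geq\ell$, and $\cR\leq C$ for the others:
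\[
\eps\,\Theta(t)\leq t\,\langle S^N(0),\tau\rangle+C\int_0^Tn_r+C_rN^{-2/3}.
\]
Letting $N\to\infty$ and then $r\to0$ proves (G3).
\end{proof}

\subsection{Phase mixing}\label{sec:mixing}
We now fix a sequence of data in $\mathcal G_N$, and extract subsequences without relabelling. By \eqref{eq:bounds}, we may assume that $u^N\overset*\rightharpoonup u$ in $L^\infty(0,T;V)$ and that $S^N(t)\dd t\to f(t)\dd t$ narrowly. The $f(t)$ are probability measures with bounded second moments.

For $\varphi\in\mathcal D$, the function $\log\varphi$ is continuous with linear growth. So (G3) gives, for almost every $t$ and all $\varphi\in\mathcal D$,
\[
\langle f(t),\log\varphi\rangle\leq\int f_0\log f_0+\bar\tau t .
\]
By the Donsker--Varadhan formula, the supremum of the left-hand side is $\int f(t)\log f(t)$, and it is infinite unless $f(t)$ is absolutely continuous. Thus $f(t)$ is a density and \eqref{eq:W4} holds.

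Let $\mu^N(t)=\eps\sum_{i\in I(T)}\delta_{z_i(t)}$. The measure $S^N(t)-\mu^N(t)$ has mass $O(1/\log N)$, and the particles in $I(T)$ obey \eqref{eq:newton} on the whole of $[0,T]$. By \eqref{eq:bounds}, for $\psi\in C_c^1(\cZ)$,
\begin{equation}\label{eq:fast}
\Big|\frac{\mathrm d}{\mathrm dt}\langle\mu^N,\psi\rangle-\frac1\eps\langle\mu^N,\cX\psi\rangle\Big|\leq C_\psi .
\end{equation}
Multiplying by $\eps$ and passing to the limit gives $\cX f=0$.

\begin{lemma}\label{lem:mixing}
Along a subsequence, $S^N(t)\to f(t)$ narrowly for almost every $t$.
\end{lemma}
\begin{proof}
In a chart of Lemma \ref{lem:charts}, consider a mode $\psi=a(x,v,h)e^{\mathrm in\cdot\theta}$, with $a\in C_c^\infty$ and $n\in\mathbb Z^3$. It satisfies $\cX\psi=\mathrm i\lambda\psi$, where $\lambda=n\cdot\Omega(h)$. We claim that $\langle\mu^N,\psi\rangle\to\langle f,\psi\rangle$ in $L^2(0,T)$.

If $\lambda\equiv0$, the functions $\langle\mu^N,\psi\rangle$ are uniformly Lipschitz by \eqref{eq:fast}, so they converge uniformly. The case $n=0$ shows that, for almost every $t$, the marginal of $\mu^N(t)$ in $(x,v,h)$ converges vaguely in the chart to that of $f(t)$.

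Otherwise the level sets of $\lambda$ have measure zero. Let $\chi$ be smooth with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Primes denote values at a second point $z'$. For $\delta>0$ we set
\[
\chi_\delta=\chi\Big(\frac{\lambda-\lambda'}\delta\Big),\qquad
\Upsilon(z,z')=\frac{\chi_\delta}{\mathrm i(\lambda-\lambda')}\,\psi\,\overline{\psi'},
\qquad\text{so that}\qquad(\cX+\cX')\Upsilon=\chi_\delta\,\psi\,\overline{\psi'} .
\]
The analogue of \eqref{eq:fast} for $\mu^N\otimes\mu^N$ and $\Upsilon$, integrated in time, gives
\[
\int_0^T|\langle\mu^N,\psi\rangle|^2\dd t\leq C_{\psi,\delta}\,\eps+\int_0^T\big\langle\mu^N\otimes\mu^N,(1-\chi_\delta)|a||a'|\big\rangle\dd t .
\]
The last test function does not depend on the angles. So the last term converges to the same expression with $f\otimes f$. That limit tends to $0$ with $\delta$, because $f(t)$ is absolutely continuous and $\{\lambda=\lambda'\}$ is a null set. Thus $\langle\mu^N,\psi\rangle\to0$ in $L^2(0,T)$. Its weak limit is $\langle f,\psi\rangle$, and the claim follows.

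Let $\mathcal U$ be the union of the charts. The modes span a dense subspace of $C_c(\mathcal U)$. So, along a subsequence, $\mu^N(t)\to f(t)$ vaguely in $\mathcal U$ for almost every $t$. Since $f(t)$ gives mass $1$ to $\mathcal U$, the convergence is narrow in $\cZ$.
\end{proof}

\subsection{The Brinkman force}\label{sec:brinkman}

\begin{lemma}\label{lem:brinkman}
We have $\int_0^T\!\int|u|^2f<\infty$, and $\eps\sum_i\cF_i\,\delta_{z_i}\dd t\to\cF[u]f\dd z\dd t$ narrowly.
\end{lemma}
\begin{proof}
Define $(a_i,b_i)=\xi_i-\bM(z_i)^{-1}\cF_i$. By \eqref{eq:bounds}, $\eps\sum_i(|a_i|^2+|b_i|^2)\leq C$. After extraction, $\eps\sum_i(a_i,b_i)\delta_{z_i}\dd t$ converges narrowly to $(a,b)f\dd z\dd t$, with $a,b\in L^2(f\dd z\dd t)$. We have to show that $a=u$ and $b=0$.

Let $G=\{i:d_i\geq rN^{-1/3}\}$ and $2\eps\rho=rN^{-1/3}$. For $i\in G$ the balls $O_i$ are disjoint, with volume proportional to $r^3\eps$. Summing \eqref{eq:iso3} gives
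\[
\eps\sum_{i\in G}\Big(\Big|a_i-\fint_{O_i}u^N\Big|^2+|b_i|^2\Big)\leq C/\rho\to0 .
\]
Since $\eps\sum_{i\notin G}|b_i|\leq Cn_r^{1/2}$, (G2) implies $b=0$.

Let $u^N_\delta$ be a mollification of $u^N$ in space at scale $\delta$. Its gradient is bounded uniformly in $N$, and $\|u^N-u_\delta^N\|_{L^2}\leq C\delta$. Hence, uniformly in time,
\[
\eps\sum_{i\in G}|a_i-u_\delta^N(x_i)|^2\leq Cr^{-3}\delta^2+o(1).
\]
The particles outside $G$ may sit where $u_\delta^N$ is large, so we truncate. Let $\pi_R$ be the projection of $\R^3$ onto the closed ball of radius $R$. It is $1$-Lipschitz and $|a_i-\pi_Ra_i|\leq|a_i|^2/R$. Splitting the sum according to $G$ and using (G2), we find
\begin{equation}\label{eq:trunc}
\limsup_N\int_0^T\eps\sum_i|a_i-\pi_Ru_\delta^N(x_i)|\dd t\leq C\Big(\frac1R+\frac\delta{r^{3/2}}+\frac R{|\log r|}\Big).
\end{equation}

For $R$ and $1/\delta$ integers, we may assume that $\pi_Ru_\delta^N$ converges weakly-$*$ in $L^\infty((0,T)\times\R^3)$ to some $U_{R,\delta}$. These fields are bounded and Lipschitz in $x$, uniformly in $N$. By Lemma \ref{lem:mixing}, we may therefore replace $S^N(t)$ by $f(t)$ when we integrate them against a smooth compactly supported function. It follows that $\pi_Ru_\delta^N\,S^N\dd t$ converges to $U_{R,\delta}f\dd z\dd t$. So $\int_0^T\!\int|a-U_{R,\delta}|f$ is bounded by the right-hand side of \eqref{eq:trunc}.

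On the other hand, $u^N_\delta$ is bounded in $L^\infty(0,T;L^6)$, so
\[
\|U_{R,\delta}-u\|_{L^2((0,T)\times\R^3)}\leq C(\delta+R^{-2}).
\]
We choose $R$ large, then $r$ small, then $\delta$ small. This produces a sequence of fields $U_{R,\delta}$ that converges to $a$ in $L^1(f\dd z\dd t)$ and to $u$ in Lebesgue measure. Since $f$ is absolutely continuous, $a=u$ almost everywhere for $f\dd z\dd t$.
\end{proof}

\subsection{Conclusion}
Passing to the limit in \eqref{eq:monopole} with Lemma \ref{lem:brinkman} gives the Stokes equation in \eqref{eq:W1}. If $\psi\in C_c^1([0,T)\times\cZ)$ is a first integral, the term of order $1/\eps$ disappears and
\[
\frac{\mathrm d}{\mathrm dt}\langle\mu^N,\psi\rangle=\eps\sum_{i\in I(T)}\Big(\partial_t\psi+v_i\cdot\nabla_x\psi+\Big(g-\frac{F_i}{m_i}\Big)\cdot\nabla_v\psi-K_i\cdot\nabla_L\psi\Big)(t,z_i).
\]
By \eqref{eq:bounds}, adding the indices $i\notin I(T)$ changes the right-hand side by $o(1)$. So (G1) and Lemma \ref{lem:brinkman} give \eqref{eq:W2}.

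It remains to prove \eqref{eq:W3}. Take $\rho=N^{1/3}$, and let $O(t)$ be the union of the balls $O_i$ over the particles with $d_i\geq2\eps\rho$. By (G2), the fraction of the other particles tends to $0$ in $L^1(0,T)$. Since $|O(t)|\leq C/N$, the restriction of $D(u^N)$ to the complement of $O(t)$ still converges weakly to $D(u)$. Inside $O(t)$ we use \eqref{eq:iso2} and the inequality $\cF_i\cdot\bM^{-1}\cF_i\geq2\cF_i\cdot\zeta-\zeta\cdot\bM\zeta$. For every $\zeta\in C_c([0,T]\times\cZ;\R^6)$, we obtain
\[
\liminf_N\int_0^t\|\nabla u^N\|_{L^2}^2\geq\int_0^t\|\nabla u\|_{L^2}^2+\int_0^t\!\!\int\big(2\cF[u]\cdot\zeta-\zeta\cdot\bM\zeta\big)f .
\]
We let $\zeta$ tend to $\bM^{-1}\cF[u]$ in $L^2(f\dd z\dd t)$. Then \eqref{eq:energy}, (G1) and Lemma \ref{lem:mixing} give \eqref{eq:W3}. This proves Theorem \ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:uni}}\label{sec:uni}

\subsection{The classical solution}
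Given $u\in C([0,T];C_b^1)$, the characteristics of the first equation in \eqref{eq:uni} are
\begin{equation}\label{eq:char}
\dot x=v,\qquad\dot v=g+\tfrac1mA(u-v),\qquad\dot L=-\Lambda L,\qquad\dot c=(\lambda_\perp-\lambda_\parallel)c(1-c^2).
\end{equation}
This vector field has divergence $-\tr A/m-2\lambda_\perp-\lambda_\parallel=-\tau$. So the solution $f$ with datum $f_0$ is multiplied by $e^{\tau t}$ along characteristics.

The direction $\hat L$ is constant, and $(\log|L|,c)$ solves a smooth autonomous equation. The values of $\langle z\rangle$ at times $0$ and $t$ are comparable. The derivatives of the backward flow of $(x,v)$ are bounded with respect to $(x,v)$, and are $O(\langle z\rangle)$ with respect to $(\hat L,c)$. Hence $\ell=\log f$ satisfies
\begin{equation}\label{eq:ell}
f\leq Ce^{-|z|^2/C},\qquad|\nabla_{x,v}\ell|\leq C\langle z\rangle,\qquad|\ell|+|\partial_t\ell|+|L||\nabla_L\ell|+|\partial_c\ell|\leq C\langle z\rangle^2,
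\end{equation}
with constants that are uniform for $u$ in bounded sets.

Let $\mathsf A(t,x)$ and $j(t,x)$ be the integrals of $Af$ and $Avf$ over $(v,L,c,s)$. Let $\tilde u(t)\in V$ be the Lax--Milgram solution of $-\Delta\tilde u+\nabla p+\mathsf A\tilde u=j$. Then $\tilde u=\Phi*(j-\mathsf A\tilde u)$, and convolution with $\Phi$ maps $L^1\cap L^4$ into $C_b^1$. So $\tilde u\in C_b^1\cap V$ is a locally Lipschitz function of $(\mathsf A,j)\in L^1\cap L^\infty$. By \eqref{eq:ell} it is Lipschitz in time.

For two fields $u_1,u_2$, the difference $f_1-f_2$ solves the transport equation of $f_1$ with source $-\frac1mA(u_1-u_2)\cdot\nabla_vf_2$. By \eqref{eq:ell},
\[
\|\tilde u_1(t)-\tilde u_2(t)\|_{C_b^1}\leq C\int_0^t\|u_1-u_2\|_{L^\infty}.
\]
The contraction principle gives a local solution of \eqref{eq:uni}, which extends as long as $\|u\|_{C_b^1}$ stays bounded.

We bound this norm by propagating moments, as in \cite{LP,HS}. The energy estimate bounds $\int|v|^2f$. Testing the fluid equation with $u$ then bounds $\|\nabla u\|_{L^2}$, hence $\|u\|_{L^6}$. Since $|L|$ decreases along \eqref{eq:char}, we have $f\leq Ce^{-|L|^2/C}$ independently of $u$. Let $\mathsf m_k(t,x)$ be the integral of $|v|^kf$ over $(v,L,c,s)$, and let $M_k=\int\mathsf m_k\dd x$. The usual interpolation gives $\mathsf m_l\leq C\mathsf m_k^{(l+3)/(k+3)}$ for $l\leq k$, and therefore
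\[
\dot M_k\leq C(1+M_k)+C\|u\|_{L^{k+3}}M_k^{(k+2)/(k+3)} .
\]
With $k=3$, this bounds $\mathsf A$ in $L^1\cap L^2$ and $j-\mathsf Au$ in $L^1\cap L^{3/2}$. By the Hardy--Littlewood--Sobolev inequality, $u$ is bounded in $L^q$ for all $6\leq q<\infty$. So all moments are bounded, $j-\mathsf Au$ is bounded in $L^1\cap L^4$, and $u$ is bounded in $C_b^1$. We obtain a global solution $(\bar f,\bar u)$, which satisfies \eqref{eq:ell} on every bounded time interval.

\subsection{Weak--strong uniqueness}
Let $(f,u)$ be any weak solution of the averaged system with datum $f_0$. We set $w=u-\bar u$ and $\ell=\log\bar f$, viewed as a function on $\cZ$. We introduce
\[
H(t)=\int f\log\frac f{\bar f},\qquad
X(t)=\int_0^t\!\!\int|f-\bar f|\,\langle z\rangle\,|w|,\qquad
Z(t)=\int_0^t\Big(\|\nabla w\|_{L^2}^2+\int|w|^2f\Big).
\]
These quantities are bounded on $(0,T)$.

Under the flow of $\cX$, the axis $e$ rotates uniformly about $L$, since $\dot e=L\times e/J_\perp$. So $c$ is a first integral, and so is $\ell$. We may use $\tau$, $E$ and $\ell$ as test functions in \eqref{eq:W2}, between $0$ and almost every $t$. To see this, multiply them by a cut-off in $|z|/R$ and, for $\ell$, by a cut-off in $|L|/\delta$ vanishing near $L=0$. These cut-offs are first integrals. Since $\bM_{II}=0$, we have $|K[u]|\leq C|L|$. By \eqref{eq:ell}, all terms are then dominated by $C\langle z\rangle(\langle z\rangle+|u|)f$, and we can let $R\to\infty$ and $\delta\to0$. In particular $\int\tau f(t)=\bar\tau$.

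\smallskip
\emph{Entropy.} Since $\cX f=0$, any function of $(x,v,L,e,s)$ integrated against $f$ may be replaced by its mean over the rotations of $e$ about $L$. The mean of $\bM_I$ is $A$. The torque is
\[
K[u]=\lambda_\perp L+(\lambda_\parallel-\lambda_\perp)(L\cdot e)e .
\]
Its mean is $\Lambda L$, and $-K[u]\cdot\nabla_Lc=(\lambda_\perp-\lambda_\parallel)c(1-c^2)$. So the mean of $\partial_t\ell+Y_{\bar u}\cdot\nabla\ell$ is the derivative of $\ell$ along \eqref{eq:char}, which equals $\tau$. Therefore
\[
\int\ell f(t)=\int f_0\log f_0+\bar\tau t+\int_0^t\!\!\int\tfrac1m\,\bM_Iw\cdot\nabla_v\ell\;f .
\]
The last integral vanishes if $f$ is replaced by $\bar f$, because $\bar f\nabla_v\ell=\nabla_v\bar f$. Together with \eqref{eq:W4}, this gives
\begin{equation}\label{eq:HX}
H(t)\leq CX(t)\qquad\text{for a.e. }t.
\end{equation}

\emph{Energy.} Testing \eqref{eq:W2} with $E$ and comparing with \eqref{eq:W3}, we get
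\[
\int_0^t\|\nabla u\|_{L^2}^2\leq\int_0^t\!\!\int F[u]\cdot u\,f .
\]
The fluid equation for $\bar u$ can be tested with any element of $V$. The force in the equation for $u$ is integrable, so $u$ is its convolution with $\Phi$. By Fubini's theorem,
\[
\int\nabla u:\nabla\bar u=\int F[\bar u]\cdot u\,\bar f=\int F[u]\cdot\bar u\,f .
\]
Expanding $\|\nabla w\|_{L^2}^2$, we obtain
\[
\int_0^t\|\nabla w\|_{L^2}^2\leq\int_0^t\!\!\int\big(F[u]f-F[\bar u]\bar f\big)\cdot w
=\int_0^t\!\!\int\Big(-w\cdot\bM_Iw\,f+F[\bar u]\cdot w\,(f-\bar f)\Big).
\]
Hence $Z\leq CX$.

Let $\mathcal H=\int(\sqrt f-\sqrt{\bar f})^2\langle z\rangle^2$. By Sobolev's inequality, $\int|w|^2\bar f\leq C\|\nabla w\|_{L^2}^2$. So the Cauchy--Schwarz inequality gives $X^2\leq CZ\int_0^t\mathcal H$, and therefore
\begin{equation}\label{eq:XH}
X(t)+Z(t)\leq C\int_0^t\mathcal H .
\end{equation}

\emph{Conclusion.} We estimate $\mathcal H$ in the manner of the weighted Pinsker inequalities of \cite{BV}. The function $\mathsf h(r)=r\log r-r+1$ satisfies $\mathsf h(r)\geq(\sqrt r-1)^2$ and $ry\leq\mathsf h(r)+e^y$, and $H=\int\mathsf h(f/\bar f)\bar f$. We use the first inequality on $\{|z|\leq R\}$. Outside this set we use $(\sqrt f-\sqrt{\bar f})^2\leq f+\bar f$ and the second inequality, with $y$ a small multiple of $\langle z\rangle^2$. By the Gaussian bound on $\bar f$,
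\[
\mathcal H\leq C(1+R^2)H+Ce^{-R^2/C},\qquad\text{hence}\qquad\mathcal H\leq CH\log(2+1/H).
\]
Combining this with \eqref{eq:HX} and \eqref{eq:XH} gives $H(t)\leq C\int_0^tH\log(2+1/H)$. By Osgood's lemma, $H=0$. Thus $f=\bar f$, and $u=\bar u$ by \eqref{eq:XH}.

All the limit points in Theorem \ref{thm:main} therefore coincide with $(\bar f,\bar u)$. The two quantities in Theorem \ref{thm:uni} then tend to $0$ uniformly on $\mathcal G_N$, and $\mathbb P(\mathcal G_N)\to1$.\qed

\section{Appendix}

The first lemma follows from a cut-off and the Bogovskii operator on an annulus, by scaling; see \cite[Chapter III]{Galdi} or the appendix of \cite{HMS}.

\begin{lemma}\label{lem:cut}
Let $U\in H^1(B(0,\rho))$ be divergence-free, and let $\mathcal C=\{\rho/2<|y|<\rho\}$. There is a divergence-free $\widetilde U\in H_0^1(B(0,\rho))$, equal to $U$ on $B(0,\rho/2)$, such that
\[
\|\nabla\widetilde U\|_{L^2(\mathcal C)}\leq C\big(\|\nabla U\|_{L^2(\mathcal C)}+\rho^{-1}\|U\|_{L^2(\mathcal C)}\big),
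\]
with $C$ independent of $\rho$ and $U$.
\end{lemma}

\begin{lemma}\label{lem:smooth}
The matrix $\cR$ is a smooth function of the positions and orientations, as long as the particles are disjoint.
\end{lemma}
\begin{proof}
Fix a configuration, and choose the cut-offs $\chi_i$ according to its smallest gap. Every nearby configuration is reached by the time-one flow $\Xi$ of $\sum_i\mathcal L_i\zeta_i$, for small $\zeta_i$ depending smoothly on that configuration. The map $\Xi$ preserves volume, is rigid near each particle, and is the identity outside a compact set. The change of unknown $u\mapsto(\nabla\Xi)^{-1}u\circ\Xi$ is an isomorphism of $V$. It turns the minimization into one on the fixed configuration, with a coercive quadratic form and boundary data that depend smoothly on the $\zeta_i$.
\end{proof}

\begin{lemma}\label{lem:charts}
Up to a null set, $\cZ$ is a countable union of open charts with coordinates $(x,v,h,\theta)\in\R^6\times\mathcal O\times\mathbb T^3$, where $\mathcal O$ is a ball of $\R^3$, in which $\cX=\Omega(h)\cdot\nabla_\theta$. For each chart and each $n\in\mathbb Z^3$, either $n\cdot\Omega$ vanishes identically or all its level sets have measure zero.
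\end{lemma}
\begin{proof}
For each species, the free top is an analytic Hamiltonian system on $\mathrm{SO}_3(\R)\times\R^3$. It has three analytic first integrals in involution: $|L|^2$, $L_3$, and either $\omega\cdot L$ if $J_s$ is not scalar, or $(Q^\top L)_3$ if it is. They are independent almost everywhere and define a proper map $h$.

The critical values of $h$ form a closed null set by Sard's theorem. Its preimage is null, because $h$ is a submersion almost everywhere. Over the regular values, the Liouville--Arnold theorem \cite[\S\S49--50]{Arnold} provides the charts. The period lattices depend analytically on $h$ by the implicit function theorem, so $\Omega$ is analytic.

It remains to exclude that $n\cdot\Omega$ is a nonzero constant $\lambda$. In that case there is a nonzero $\psi\in C_c^\infty$ with $\cX\psi=\mathrm i\lambda\psi$. Since $\cX$ is linear in $L$, the function $\psi_\sigma$ obtained by replacing $L$ with $\sigma L$ satisfies $\cX\psi_\sigma=\mathrm i\lambda\sigma^{-1}\psi_\sigma$. As $\cX$ is antisymmetric, $\psi_\sigma$ is orthogonal to $\psi$ in $L^2$ for $\sigma\neq1$. This contradicts the convergence $\ps_\sigma\to\psi$ as $\sigma\to1$.
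\end{proof}

\end{document}
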